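\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Quasi-invariant measures for amenable groups\\ of interval diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an amenable group of $C^2$ diffeomorphisms of $[0,1]$ containing an element without interior fixed points has a quasi-invariant Radon measure on $(0,1)$. This establishes Beklaryan's criterion for $C^2$ actions, with no algebraic assumption besides amenability. The same method shows that every amenable group of orientation-preserving real-analytic diffeomorphisms of a compact interval is metabelian.
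\end{abstract}

\section{Introduction}

Throughout, homeomorphisms preserve orientation, measures are non-zero, and groups are discrete unless we say otherwise. A Radon measure $\mu$ on an open interval is {\em quasi-invariant} for a group $G$ of homeomorphisms if each $g_*\mu$, $g\in G$, is a constant multiple of $\mu$. When $G$ has no global fixed point, such a measure semiconjugates the action to an affine one \cite[\S1.1]{GR}.

With the amenability problem for Thompson's group $F$ in mind, Beklaryan \cite{bek} announced, and later withdrew, the following statement.

\medskip
\noindent{\bf Criterion:} {\em An amenable group of homeomorphisms of the line that contains a fixed-point-free element has a quasi-invariant Radon measure.}
\medskip

Building on work of Plante \cite{plante}, Guelman and Rivas \cite{GR} proved the Criterion for the groups obtained by finitely many extensions from groups of locally subexponential growth. Their proof is an induction along a normal series, and they left open the case of a general amenable group. The non-amenability of $F$ has since been proved by OpenAI \cite{openai}, by a direct argument; see also \cite{KL,jus}. We prove the Criterion for all amenable groups, provided that the action is of class $C^2$ on the compactified line.

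\medskip
\noindent{\bf Theorem A:} {\em Let $G$ be an amenable subgroup of $\Diff^2_+([0,1])$. If some $T\in G$ has no fixed point in $(0,1)$, then $G$ has a quasi-invariant Radon measure on $(0,1)$.}
\medskip

The standard action of $F$ has no quasi-invariant Radon measure, and by Ghys and Sergiescu \cite{GS} it is conjugate to a $C^\infty$ action on $[0,1]$. So Theorem A includes the case for which the Criterion was designed. It also applies to groups that have no element of small support, such as groups of real-analytic diffeomorphisms. For those we can dispense with $T$.

\medskip
\noindent{\bf Theorem B:} {\em Let $G$ be an amenable subgroup of $\Diff^2_+([0,1])$ in which every non-trivial element has finitely many fixed points. Then $G$ is metabelian. Consequently, a subgroup of $\Diff^\omega_+([0,1])$ is amenable if and only if it is metabelian, and a subgroup of $\Diff^\omega_+(S^1)$ is amenable if and only if it is virtually metabelian.}
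\medskip

It is an old problem whether the Tits alternative holds for real-analytic diffeomorphisms in dimension one, see \cite{ghys,FS}. Theorem B is this alternative with ``contains a non-abelian free group'' weakened to ``is not amenable''. The analytic statements were known for solvable groups (Ghys \cite{ghys}) and for elementary amenable groups (Navas \cite{navas-moy}).

\begin{rem}
The element $T$ cannot be omitted from Theorem A: the elementary amenable groups of Brin \cite{brin} and Navas \cite{navas-moy} provide smooth actions with no quasi-invariant Radon measure. Our proof uses differentiability at the endpoints, and we make no claim about general actions by homeomorphisms. Nor does the proof produce free subgroups.
\end{rem}

Our main tool is the idea of \cite{openai}. One colours intervals by points of a Hilbert ball. The colour of an interval is obtained by averaging the colours of some smaller intervals and applying a Lipschitz map without approximate fixed points. In \cite{openai} the contradiction comes from the transitivity of $F$ on pairs of dyadic intervals. No such transitivity is available to us, and we replace it in two ways. If the group is locally non-discrete, we average over a continuum of subintervals. This makes the colouring stable under $C^2$ perturbations, so that we can use the flows which appear in the closure of the group, as in the work of Nakai \cite{nakai} and Rebelo \cite{rebelo}. If the group is locally discrete, we show that elements close to the identity fix entire Cantor sets, and we use $T$ to pull two such sets apart.

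\subsection{Proximal actions}

\begin{defi}
A group $G$ of homeomorphisms of $(0,1)$ is {\em proximal} if there is a non-empty closed invariant set $\Lambda\subseteq(0,1)$, without isolated points, with the following property: for every compact interval $K\subset(0,1)$ and every open interval $U$ meeting $\Lambda$, some $g\in G$ maps $K$ into $U$.
\end{defi}

\begin{lem}\label{lem:prox}
A finitely generated amenable group of homeomorphisms of $(0,1)$ without global fixed points either preserves a Radon measure or is proximal.
\end{lem}

\begin{proof}
We use the following classification of actions of finitely generated groups without global fixed points \cite{malyutin}, \cite[\S3.5]{GOD}. If there is no invariant Radon measure, then there is a unique minimal closed invariant set $\Lambda$, and it has no isolated points. Collapsing its gaps gives a minimal action on a line, which either commutes with a fixed-point-free homeomorphism, or can send any compact interval into any open interval.

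In the second case $G$ is proximal. In the first case $G$ acts minimally on a quotient circle, where by amenability it preserves a probability measure. This measure has no atoms, so it pulls back to an invariant Radon measure on $(0,1)$.
\end{proof}

From now on all groups are subgroups of $\Diff^2_+([0,1])$. Recall the usual control of distortion: if $g_1,\dots,g_n$ are taken from a fixed finite set, then the oscillation of $\log(g_n\cdots g_1)'$ on an interval $J$ is at most a constant times $\sum_{i<n}|g_i\cdots g_1(J)|$. The next lemma is a simple case of Sacksteder's theorem.

\begin{lem}\label{lem:sack}
If $b_1,b_2$ map a compact interval $K$ onto disjoint subintervals of $K$, then $(b_1^nb_2)'\to0$ uniformly on $K$.
\end{lem}

\begin{proof}
The intervals $b_1^nb_2(K)$, $n\ge0$, are pairwise disjoint. So their lengths tend to $0$, and the distortion of $b_1^nb_2$ on $K$ is bounded.
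\end{proof}

A point $q\in(0,1)$ is {\em hyperbolic} if some $h\in G$ fixes $q$ and has $h'(q)<1$. The set of hyperbolic points is $G$-invariant. We call $g$ a {\em contraction} of a compact interval $I$ if $g(I)\subset\operatorname{int}I$ and $g'<1$ on $I$. If $G$ is proximal and $I$ meets $\Lambda$, the fixed point in $I$ of a contraction $g\in G$ belongs to $\Lambda$. Hence, by Lemma \ref{lem:sack}, the hyperbolic points of $\Lambda$ are dense in $\Lambda$.

\begin{defi}
We write $u_n\to\id$ {\em boundedly} on a compact interval $J$ if $u_n\to\id$ uniformly on $J$ and the $u_n''$ are uniformly bounded on $J$. The group $G$ is {\em discrete at} $q$ if, whenever $u_n\in G$ and $u_n\to\id$ boundedly on a neighbourhood of $q$, we have $u_n(q)=q$ for all large $n$.
\end{defi}

Bounded convergence implies that $u_n'\to1$ uniformly on $J$. It is preserved by $C^2$ changes of coordinates.

\subsection{Renormalization near a fixed point}

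The two lemmas below are classical in substance, and go back to Sternberg, Szekeres and Kopell (see \cite{navas-book}). We prove them in the form we need.

\begin{lem}\label{lem:chart}
Let $r\in\Diff_+^2([0,1])$ preserve an open interval $W$ on which $r^n$ converges to a fixed point $q$. Assume that $q$ is an endpoint of $W$ or that $r'(q)<1$, and fix $x_0\in W$. Then the maps
$$\tau_n=\frac{r^n-r^n(x_0)}{(r^n)'(x_0)}$$
converge in $C^2$ on compact subsets of $W$ to a diffeomorphism $\tau$ from $W$ onto an interval. Moreover $\tau r\tau^{-1}$ is affine, with slope $r'(q)$.
\end{lem}

\begin{proof}
Under either assumption, $\sum_n|r^n(J)|<\infty$ for each compact interval $J\subset W$. By control of distortion, $\sum_n\sup_J(r^n)'<\infty$. Thus
$$\frac{\tau_n''}{\tau_n'}=\sum_{i<n}\Big(\frac{r''}{r'}\circ r^i\Big)(r^i)'$$
converges uniformly on $J$. Since $\tau_n(x_0)=0$ and $\tau_n'(x_0)=1$, the first claim follows. The second holds because $\tau_nr\tau_{n+1}^{-1}$ is affine with slope $r'(r^n(x_0))$.
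\end{proof}

\begin{lem}\label{lem:kopell}
Let $r\in G$ preserve $W=(0,b)$, with $r(x)<x$ on $W$. Suppose that each $g\in G$ satisfies $r^k\le g\le r^{-k}$ near $0$ for some $k$. Then for every $g\in[G,G]$ we have $r^{-n}gr^n\to\id$ in $C^2$ on compact subsets of $W$.
\end{lem}

\begin{proof}
Take $\tau_n$ and $\tau$ from Lemma \ref{lem:chart} and put $\hat r=\tau r\tau^{-1}$. Let $g\in G$ and $g_n=r^{-n}gr^n$. On any compact subset of $W$ we have $r^k\le g_n\le r^{-k}$ for large $n$. Also $\tau_ng_n\tau_n^{-1}=A_ngA_n^{-1}$, where $A_n=\tau_nr^{-n}$ is affine with slope tending to infinity. On compact subsets of $\tau(W)$ these maps are therefore bounded, their derivatives tend to $g'(0)$, and their second derivatives tend to $0$.

So $(g_n)$ is relatively compact for $C^2$ convergence on compact subsets of $W$. Each limit has the form $\tau^{-1}\hat g\tau$, where $\hat g$ is affine with slope $g'(0)$ and $\hat r^k\le\hat g\le\hat r^{-k}$ on $\tau(W)$.

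If $r'(0)=1$, then $\tau(W)=\R$, $g'(0)=1$, and $\hat g$ is a translation. Otherwise $\hat r$ is a homothety, $\tau(W)$ is a half-line issuing from its centre, and the inequalities force $\hat g$ to fix this centre. In both cases all the limits, for all $g\in G$, lie in one abelian group of diffeomorphisms of $W$. If $g$ is a product of commutators, the only possible limit is thus the identity.
\end{proof}

Of course, the symmetric statement holds at the endpoint $1$.

\subsection{The Hilbert space of an invariant mean}\label{sec:hilbert}

Let $\B$ be the closed unit ball of the real Hilbert space $\ell^2$. By a theorem of Benyamini and Sternfeld \cite{BS}, there are a map $\Phi:\B\to\B$ and constants $L\ge1$, $\kappa>0$ such that for all $a,b$
\begin{equation}\label{eq:BS}
\|\Phi(a)-\Phi(b)\|\le L\|a-b\|,\qquad \|\Phi(a)-a\|\ge\kappa .
\end{equation}
We fix them once and for all.

Suppose that $G$ is amenable. Choose a right-invariant mean on $G$ and a non-principal ultrafilter $\mathcal U$ on $\N$. For bounded maps $a,b:G\times\N\to\ell^2$, put
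$$\langle a,b\rangle=\mathop{\mathrm{mean}}_{\gamma\in G}\ \lim_{n\to\mathcal U}\ \langle a(\gamma,n),b(\gamma,n)\rangle_{\ell^2}.$$
Dividing by null vectors and completing, we obtain a Hilbert space $\mathcal H$. It carries the orthogonal representation $(\pi(g)a)(\gamma,n)=a(\gamma g,n)$. Two maps define the same vector if, for each $\gamma$, they agree for all large $n$.

The classes of $\B$-valued maps form a convex invariant subset of the unit ball of $\mathcal H$. Composition with $\Phi$ defines a self-map of this subset, again denoted by $\Phi$. It commutes with $\pi$ and it still satisfies \eqref{eq:BS}.

\section{Proof of Theorem A}

\subsection{The non-discrete case}

Let $q$ be a hyperbolic point, fixed by $h\in G$ with $h'(q)=\lambda<1$, and let $U$ be its basin of attraction for $h$. Lemma \ref{lem:chart} gives a $C^2$ chart that identifies $U$ with $\R$, the point $q$ with $0$, and $h$ with $x\mapsto\lambda x$.

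\begin{prop}\label{prop:nd}
Suppose that $G$ is amenable and is not discrete at $q$. Then, in this chart, every $g\in G$ is a M\"obius map on $U\cap g^{-1}(U)$.
\end{prop}

\begin{proof}
We work in the chart, and assume that some $g\in G$ is not M\"obius on the interval $V=U\cap g^{-1}(U)$. Let $\overline G$ be the set of $C^2$ diffeomorphisms between open intervals of $U=\R$ which, on each compact subinterval, are $C^2$ limits of elements of $G$. This set is stable under composition, inversion, and $C^2$ convergence on compact sets.

\medskip
\noindent{\em Step 1. Some elements of $\overline G$.}
There are $u_n\in G$ with $u_n\to\id$ boundedly near $0$ and $u_n(0)\ne0$. Choose $k_n\to\infty$ such that $\lambda^{-k_n}|u_n(0)|\in(\lambda,1]$. A subsequence of $h^{-k_n}u_nh^{k_n}$ converges, in $C^2$ on compact sets, to a non-trivial translation. Its conjugates by powers of $h$ generate a dense group of translations. So $\overline G$ contains all translations.

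For $x\in V$, the maps $y\mapsto\lambda^{-k}(g(x+\lambda^ky)-g(x))$ belong to $\overline G$ and converge to $y\mapsto g'(x)y$. As $g'$ is not constant, its values fill an interval. Hence $\overline G$ contains all increasing affine maps.

Let $\mathcal S$ be the group of germs along $[0,1]$ of the elements of $\overline G$ that fix $0$ and $1$. Consider the homomorphism
$$w:\mathcal S\to\R^2,\qquad w(\varphi)=(\log\varphi'(0),\log\varphi'(1)).$$
We claim that its image is dense. For $x<y$ in $V$ put $Q(x,y)=(g(y)-g(x))/(y-x)$. Composing $g$ on both sides with affine maps, we see that the image contains the vectors
$$\Big(\log\frac{g'(x)}{Q(x,y)},\ \log\frac{g'(y)}{Q(x,y)}\Big).$$
Together with $0$ they form a connected set. If the image is not dense, the identity component of its closure is contained in a line, and so all these vectors lie on one line through $0$. As $y\to x$ they equal
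$$\frac{g''(x)}{2g'(x)}(y-x)\,(-1,1)+o(y-x).$$
Since $g''$ is not identically zero, the line is spanned by $(-1,1)$. That is, $g'(x)g'(y)=Q(x,y)^2$. This says that
$$\frac1{g(y)-g(x)}-\frac1{g'(x)(y-x)}$$
does not depend on $y>x$. Then $g$ is M\"obius on $V$, contrary to our assumption. The claim follows.

\medskip
\noindent{\em Step 2. The colouring.}
Fix $0<\delta<1/(2L)$. In the rest of the proof $I$ and $J$ denote non-degenerate compact intervals of $U=\R$, and $|I|$ is the length in the chart. Let $\nu_I$ be the normalized Lebesgue measure on
$$\{(x,y)\in I^2:\ 0<y-x\le\delta|I|\},$$
viewed as a probability measure on the subintervals $[x,y]$ of $I$. For a $C^2$ embedding $u:I\to\R$ put $\eta(u,I)=|I|\sup_I|u''/u'|$. In total variation norm,
\begin{equation}\label{eq:tv}
\|\nu_I-\nu_J\|\le4\Big(1-\frac{|J|}{|I|}\Big)\ \text{ for }J\subseteq I,
\qquad\quad
\|u_*\nu_I-\nu_{u(I)}\|\le6\,\eta(u,I).
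\end{equation}
The first inequality holds because $\nu_J$ is $\nu_I$ conditioned on a set of measure $(|J|/|I|)^2$. For the second, normalize so that $I=u(I)=[0,1]$, and write $\eta=\eta(u,I)$. Then $e^{-\eta}\le u'\le e^{\eta}$. Both measures dominate $e^{-2\eta}\nu_I$ on the set $\{y-x\le\delta e^{-\eta}\}$, whose $\nu_I$-measure is at least $e^{-\eta}$. So their distance is at most $2(1-e^{-3\eta})\le 6\eta$. Note that the constants in \eqref{eq:tv} do not depend on $\delta$.

For $\gamma\in G$, let $\ell(\gamma I)$ be the length of $\gamma(I)$ in the original coordinate of the interval on which $G$ acts. Define $p_n(\gamma,I)\in\B$ by
$$
p_n(\gamma,I)=
\begin{cases}
\Phi\Big(\displaystyle\int p_n(\gamma,J)\,d\nu_I(J)\Big)&\text{if }\ell(\gamma I)\ge1/n,\\[2mm]
0&\text{otherwise.}
\end{cases}
$$
Each step of the recursion multiplies lengths by at most $\delta$, and $\gamma$ is uniformly continuous on $I$. So the recursion stops after finitely many steps, and it defines a Borel function of $I$.

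Let $u\in G$ with $u(I)\subset U$. We claim that
\begin{equation}\label{eq:stab}
\|p_n(\gamma u,I)-p_n(\gamma,u(I))\|\le12L\,\eta(u,I).
\end{equation}
We argue by induction on the depth of the recursion that defines $p_n(\gamma u,I)$. If $\ell(\gamma uI)<1/n$, both colours vanish. Otherwise, since $\eta(u,J)\le\delta\eta(u,I)$ for $\nu_I$-almost every $J$, the left side is at most
$$L\Big(\int\|p_n(\gamma u,J)-p_n(\gamma,u(J))\|\,d\nu_I(J)+\|u_*\nu_I-\nu_{u(I)}\|\Big)\le L(12L\delta+6)\,\eta(u,I).$$
As $L\delta<1/2$, this proves \eqref{eq:stab}.

Let $\xi_I\in\mathcal H$ be the class of $(\gamma,n)\mapsto p_n(\gamma,I)$, and let $m_I$ be the class of $(\gamma,n)\mapsto\int p_n(\gamma,J)\,d\nu_I(J)$. By \eqref{eq:tv},
\begin{equation}\label{eq:lip}
\|p_n(\gamma,I)-p_n(\gamma,J)\|\le4L\Big(1-\frac{|J|}{|I|}\Big)\qquad\text{if }J\subseteq I\text{ and }\ell(\gamma J)\ge1/n .
\end{equation}
Two nearby intervals can be compared through their convex hull. Thus, on any compact set of intervals, $p_n(\gamma,\cdot)$ has a fixed modulus of continuity as soon as $n$ is large in terms of $\gamma$. It follows that $I\mapsto\xi_I$ is continuous. It also follows that $m_I$ and $\int\xi_J\,d\nu_I(J)$ are approximated by the same Riemann sums. Therefore
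\begin{equation}\label{eq:rec}
m_I=\int\xi_J\,d\nu_I(J),\qquad\xi_I=\Phi(m_I).
\end{equation}

\medskip
\noindent{\em Step 3. Correlations between distant intervals.}
Put $c(I,J)=\langle\xi_I,\xi_J\rangle$. By \eqref{eq:stab} we have $\|\pi(u)\xi_I-\xi_{u(I)}\|\le12L\eta(u,I)$. Since $\pi$ is orthogonal and $c$ is continuous, every $\varphi\in\overline G$ defined on $I\cup J$ satisfies
\begin{equation}\label{eq:c}
|c(\varphi(I),\varphi(J))-c(I,J)|\le12L\big(\eta(\varphi,I)+\eta(\varphi,J)\big).
\end{equation}
In particular $c$ is invariant under increasing affine maps. On pairs of disjoint intervals it is thus determined by the function
$$\Psi(z)=c\big([-e^{-s},0],\,[1,1+e^{-t}]\big),\qquad z=(s,t)\in\R^2.$$
We have $|\Psi|\le1$, and by \eqref{eq:lip} the function $\Psi$ is $4L$-Lipschitz in each variable.

Let $\varphi\in\mathcal S$. When $\min(s,t)$ is large, $\varphi$ sends the pair of intervals with parameter $z$ to the pair with parameter $z-w(\varphi)+O(e^{-\min(s,t)})$. By \eqref{eq:c}, there is a constant $C_\varphi$, {\em independent of $\delta$}, such that for all $z$
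$$|\Psi(z-w(\varphi))-\Psi(z)|\le C_\varphi\,e^{-\min(s,t)}.$$

By Step 1 we can fix $\varphi_0\in\mathcal S$, independently of $\delta$, so that both coordinates of $z_0=-w(\varphi_0)$ are positive. Summing a geometric series, we see that $\Psi_\infty(z)=\lim_k\Psi(z+kz_0)$ exists, and that $|\Psi_\infty(z)-\Psi(z)|\le C_1e^{-\min(s,t)}$ with $C_1$ independent of $\delta$. The function $\Psi_\infty$ is Lipschitz and invariant under the dense group $w(\mathcal S)$. So it equals a constant $c_0\in[-1,1]$. We conclude that, for disjoint $I$ and $J$,
\begin{equation}\label{eq:decay}
|c(I,J)-c_0|\le C_1\,\frac{\max(|I|,|J|)}{\operatorname{dist}(I,J)}.
\end{equation}

\medskip
\noindent{\em Step 4. The contradiction.}
Let $J'$ be an interval of length at most $\delta|I|$. A $\nu_I$-random interval comes within distance $\sqrt\delta\,|I|$ of $J'$ with probability at most $8\sqrt\delta$. So \eqref{eq:rec} and \eqref{eq:decay} give
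$$|\langle m_I,\xi_{J'}\rangle-c_0|\le\varepsilon,\qquad\text{where }\varepsilon=(C_1+16)\sqrt\delta .$$
Now let $J\subseteq I$. Integrating in $J'$, we find that $\|m_I\|^2$, $\|m_J\|^2$ and $\langle m_I,m_J\rangle$ are all within $\varepsilon$ of $c_0$. Hence $\|m_I-m_J\|\le2\sqrt\varepsilon$, and so $\|\xi_I-\xi_J\|\le2L\sqrt\varepsilon$. Integrating this against $\nu_I$ yields
$$\kappa\le\|\Phi(m_I)-m_I\|=\|\xi_I-m_I\|\le2L\sqrt\varepsilon,$$
which is false for small $\delta$.
\end{proof}

\begin{cor}\label{cor:affine}
Let $G$ be amenable and proximal. If $G$ is not discrete at some hyperbolic point of $\Lambda$, then its action on $(0,1)$ is conjugate to an affine action on $\R$.
\end{cor}

\begin{proof}
Let $\tau:U\to\R$ be the chart used above. Every compact interval $K\subset(0,1)$ is sent into $U$ by some $a\in G$. By Proposition \ref{prop:nd}, the embedding $\tau a|_K$ is independent of $a$ up to post-composition with a M\"obius map. Exhausting $(0,1)$ by compact intervals, we obtain an embedding of $(0,1)$ as an open arc of $\R\mathrm P^1$ on which $G$ acts by M\"obius maps. If the complement of the arc is a point, the action is affine. Otherwise $G$ fixes both ends of the arc, and the action is conjugate to an action by translations.
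\end{proof}

\subsection{The discrete case}

We first record an elementary fact about rescaling.

\begin{lem}\label{lem:zoom}
Let $a_n$ be positive words, of lengths tending to infinity, in a fixed finite set of contractions of $I$. Suppose that $u_n\to\id$ boundedly on $I$, and that $a_n(I)$ contains both a fixed point of $u_n$ and a point where $u_n'=1$. Then $a_n^{-1}u_na_n\to\id$ boundedly on each compact subinterval of $\operatorname{int}I$.
\end{lem}

\begin{proof}
Put $\ell_n=|a_n(I)|$, so that $\ell_n\to0$. By the chain rule and a geometric series, $a_n''/a_n'$ is uniformly bounded on $I$. Hence $a_n'$ is comparable to $\ell_n$ on $I$. On $a_n(I)$ we have $u_n-\id=O(\ell_n^2)$. So, on a compact subinterval of $\operatorname{int}I$, the map $v_n=a_n^{-1}u_na_n$ eventually takes values in $I$, satisfies $v_n-\id=O(\ell_n)$, and has bounded derivative. The second derivative is bounded because
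$$\frac{v_n''}{v_n'}=\frac{a_n''}{a_n'}+\Big(\frac{u_n''}{u_n'}\circ a_n\Big)a_n'-\Big(\frac{a_n''}{a_n'}\circ v_n\Big)v_n'.$$
\end{proof}

The next lemma passes from single points to Cantor sets.

\begin{lem}\label{lem:cantor}
Let $G$ be proximal, and discrete at every hyperbolic point of $\Lambda$. Let $g_1,\dots,g_D\in G$, with $D\ge2$, be contractions with pairwise disjoint images of a compact interval $I\subset(0,1)$ that meets $\Lambda$. Let $C\subset I$ be the Cantor set such that $C=\bigcup_jg_j(C)$. If $u_n\in G$ and $u_n\to\id$ boundedly on $I$, then $u_n$ fixes $C$ pointwise for all large $n$.
\end{lem}

\begin{proof}
Let $q_1,q_2$ be the fixed points of $g_1,g_2$ in $I$. Consider the points $a(q_i)$, where $a$ is a positive word in the $g_j$. They are hyperbolic points of $\Lambda$, they lie in $\operatorname{int}I$, and they are dense in $C$.

Suppose that, after passing to a subsequence, no $u_n$ fixes $C$ pointwise. Choose a shortest word $b_n$ such that $u_n$ moves $b_n(q_1)$ or $b_n(q_2)$. By discreteness, the length of $b_n$ tends to infinity. Passing to a further subsequence, we may write $b_n=a_ng_j$ and assume that $u_n$ moves $b_n(q_i)$, with $i$ and $j$ independent of $n$.

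By minimality, $u_n$ fixes $a_n(q_1)$ and $a_n(q_2)$, so $u_n'=1$ somewhere between them. By Lemma \ref{lem:zoom}, $a_n^{-1}u_na_n\to\id$ boundedly near $g_j(q_i)$. But all these maps move $g_j(q_i)$. This contradicts discreteness.
\end{proof}

\begin{prop}\label{prop:d}
Let $G$ be finitely generated, proximal, and discrete at every hyperbolic point of $\Lambda$. Suppose that some $T\in G$ satisfies $T(x)>x$ on $(0,1)$, and that each $g\in G$ satisfies $T^{-k}\le g\le T^k$ for some $k$. Then $G$ is not amenable.
\end{prop}

\begin{proof}
Put $N=[G,G]$. Lemma \ref{lem:kopell}, applied at both endpoints, shows that for every $g\in N$
\begin{equation}\label{eq:ends}
T^{-n}gT^n\to\id\quad\text{in $C^2$ on compact subsets of $(0,1)$, as }n\to\pm\infty.
\end{equation}

\medskip
\noindent{\em Step 1. Given a compact interval $K\subset(0,1)$ and an open interval $U$ meeting $\Lambda$, every coset of $N$ contains an element $g$ with $g(K)\subset U$ and $g'<1$ on $K$.}

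The group $N$ has no global fixed point in $(0,1)$. Indeed, any $x$ lies in a compact interval that some $b_1,b_2\in G$ map onto disjoint subintervals of itself, and then $b_1b_2(x)\ne b_2b_1(x)$.

For this paragraph, identify $(0,1)$ topologically with $\R$ so that $T(x)=x+1$. Let $S$ be a finite symmetric generating set of $G$, and let $k\ge1$ bound the displacement of its elements. By \eqref{eq:ends}, the displacement of any element of $N$ tends to $0$ at $\pm\infty$. Choose $a\in N$ with $a(0)>k+1$. For a large integer $n$, put
$$b=a\,T^na^{-1}T^{-n}\in N,\qquad y=n+a(0).$$
Then $b(1)>a(0)>k+1$ and $b(y)=a(n)<n+1<y-k$. So each $sb$, with $s\in S$, maps $K_0=[1,y]$ into itself. Taking products, we find in every coset of $N$ an element that maps $K_0$ into itself. The interior of $K_0$ meets $\Lambda$, because $\Lambda$ is $T$-invariant.

Choose $a_1,a_2\in G$ with $a_1(K)\subset K_0$ and $a_2(K_0)\subset U$. Inserting between them one of the elements just found, we get an element of any prescribed coset that maps $K$ into $U$.

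To control the derivative, we may assume that $U\subset K$. Take disjoint open intervals $U_1,U_2\subset U$ meeting $\Lambda$. Choose $b_1\in N$, and $b_2$ in the prescribed coset, with $b_i(K)\subset U_i$. By Lemma \ref{lem:sack}, the element $b_1^nb_2$ works for large $n$.

\medskip
\noindent{\em Step 2. A sequence that pulls intervals apart.}
Fix a compact interval $V\subset(0,1)$ whose interior meets $\Lambda$. By Step 1 there are contractions $r,\tilde r\in G$ of $V$ with disjoint images, and with $r\in T^{-1}N$. Let $q$ be the fixed point of $r$ in $V$.

Since $T^2r^2\in N$, it follows from \eqref{eq:ends} that $r^2<T^{-1}$ near $0$. So $r$ has a least fixed point $q_0$ in $(0,1)$, and $r(x)<x$ on $W=(0,q_0)$. Moreover $r$ satisfies the hypothesis of Lemma \ref{lem:kopell}. Note that $W$ and $V$ are disjoint. Put
$$s_n=T^nr^n\in N.$$
We claim that, as $n\to+\infty$:
\begin{enumerate}
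\item[(i)] $s_n^{-1}s_{n+1}\to\id$ boundedly on compact subintervals of $W$;
\item[(ii)] for each $g\in N$, $\ s_n^{-1}gs_n\to\id$ boundedly on compact subintervals of $\operatorname{int}V$.
\end{enumerate}
Since $s_n^{-1}s_{n+1}=r^{-n}(Tr)r^n$ and $Tr\in N$, claim (i) follows from Lemma \ref{lem:kopell}. For (ii), put $u_n=T^{-n}gT^n$. By \eqref{eq:ends} and Lemma \ref{lem:cantor}, for large $n$ the map $u_n$ fixes pointwise the Cantor set defined by $r$ and $\tilde r$. This set contains $q$, so $u_n(q)=q$ and $u_n'(q)=1$. Now Lemma \ref{lem:zoom} applies to $s_n^{-1}gs_n=r^{-n}u_nr^n$.

\medskip
\noindent{\em Step 3. The colouring.}
Assume that $G$ is amenable, and fix an integer $D\ge 2$ with $D>4L^2/\kappa^2$. Choose $n_0\ge1$ so that $T^{-n}(V)\subset W$ for all $n\ge n_0$. The intervals
$$V_j=T^{jn_0}(\operatorname{int}V),\qquad j=1,\dots,D,$$
are pairwise disjoint and meet $\Lambda$. Let $I\subset(0,1)$ be a compact interval containing all of them. By Step 1 there are contractions $g_1,\dots,g_D\in N$ of $I$ with $g_j(I)\subset V_j$. Let $C$ be the Cantor set that they define. For $\gamma\in G$ put
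$$
p_n(\gamma)=
\begin{cases}
\Phi\Big(\dfrac1D\displaystyle\sum_{j=1}^Dp_n(\gamma g_j)\Big)&\text{if }\operatorname{diam}\gamma(C)\ge1/n,\\[2mm]
0&\text{otherwise.}
\end{cases}
$$
The recursion stops after finitely many steps. Since $g_j(C)\subset C$, the colour $p_n(\gamma)$ depends only on the restriction of $\gamma$ to $C$. Let $\xi\in\mathcal H$ be the class of $(\gamma,n)\mapsto p_n(\gamma)$. Then
$$\xi=\Phi(m),\qquad\text{where }m=\frac1D\sum_j\pi(g_j)\xi,$$
and $\xi$ is fixed by every element that fixes $C$ pointwise. Applying Lemma \ref{lem:cantor} to $\alpha^{-1}u_n\alpha$, we obtain for all $\alpha,u_n\in G$:
\begin{equation}\label{eq:local}
\text{if $u_n\to\id$ boundedly on $\alpha(I)$, then $\pi(u_n)$ fixes $\pi(\alpha)\xi$ for all large $n$.}
\end{equation}

\medskip
\noindent{\em Step 4. The contradiction.}
Let $P$ be the orthogonal projection onto the $N$-invariant vectors of $\mathcal H$. It commutes with $\pi(G)$, and $P\pi(g)=P$ for $g\in N$. We claim that
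\begin{equation}\label{eq:orth}
\langle\pi(g_j)\xi,\pi(g_k)\xi\rangle=\|P\xi\|^2\qquad\text{for }j<k.
\end{equation}
Put $\alpha=T^{-kn_0}g_j$ and $\beta=T^{-kn_0}g_k$, so that $\alpha(I)\subset W$ and $\beta(I)\subset\operatorname{int}V$. The left side of \eqref{eq:orth} equals $\langle\pi(s_n\alpha)\xi,\pi(s_n\beta)\xi\rangle$ for every $n$.

By (i) and \eqref{eq:local}, the sequence $\pi(s_n\alpha)\xi$ is eventually equal to a fixed vector $\zeta$, and $P\zeta=P\pi(\alpha)\xi$. By (ii) and \eqref{eq:local}, each $g\in N$ fixes $\pi(s_n\beta)\xi$ for large $n$. As in Mautner's lemma, every weak limit point of this second sequence is then $N$-invariant, and hence equals $P\pi(\beta)\xi$. So the left side of \eqref{eq:orth} is
$$\langle\zeta,P\pi(\beta)\xi\rangle=\langle P\pi(\alpha)\xi,P\pi(\beta)\xi\rangle=\|\pi(T^{-kn_0})P\xi\|^2=\|P\xi\|^2,$$
as claimed.

By \eqref{eq:orth}, the vectors $\pi(g_j)\xi-P\xi$ are pairwise orthogonal. They have norm at most $1$, so $\|m-P\xi\|\le1/\sqrt D$. Since $g_j$ fixes $P\xi$, this gives $\|\pi(g_j)m-m\|\le2/\sqrt D$. Applying $\Phi$, we get $\|\pi(g_j)\xi-\xi\|\le2L/\sqrt D$. Averaging over $j$,
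$$\|m-\Phi(m)\|\le2L/\sqrt D<\kappa,$$
which contradicts \eqref{eq:BS}.
\end{proof}

\subsection{Construction of the measure}

\noindent{\bf Proof of Theorem A:} Replacing $T$ by its inverse if necessary, assume that $T(x)>x$ on $(0,1)$. Let $M$ be the normal closure of $T$ in $G$.

We first show that any subgroup $H$ generated by finitely many conjugates $T_1=T,T_2,\dots,T_k$ of $T$ preserves a Radon measure. If not, $H$ is proximal by Lemma \ref{lem:prox}. The product $T_*=T_1\cdots T_k$ satisfies $\id<T_i\le T_*$ on $(0,1)$, so every element of $H$ lies between two powers of $T_*$. As $H$ is amenable, Proposition \ref{prop:d} shows that it fails to be discrete at some hyperbolic point of $\Lambda$. By Corollary \ref{cor:affine}, its action is conjugate to an affine action. The $T_i$ have no fixed points, so they become translations. Then $H$ preserves a Radon measure after all.

Let $\mathcal M$ be the set of $T$-invariant Radon measures that give mass $1$ to the fundamental domains $[x,T(x))$. It is the set of probability measures on the circle $(0,1)/\langle T\rangle$, so it is convex and compact in the vague topology. For each $H$ as above, the $H$-invariant measures form a non-empty closed convex subset of $\mathcal M$. By the finite intersection property, the compact convex set $\mathcal M_0$ of $M$-invariant measures in $\mathcal M$ is non-empty.

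The last step is a variant of an argument of Plante \cite{plante}. Let $\mu\in\mathcal M_0$ and $g\in G$, and put $T'=g^{-1}Tg\in M$. The measure $g_*\mu$ is $M$-invariant, and the mass that it gives to a fundamental domain of $T$ is $\lambda_g=\mu([y,T'(y)))>0$, for any $y$. Define $k_n$ by $T^{k_n}(y)\le T'^n(y)<T^{k_n+1}(y)$. Then
$$k_n\le\mu([y,T'^n(y)))=n\lambda_g\le k_n+1,$$
so $\lambda_g=\lim k_n/n$ does not depend on $\mu$. Therefore $\mu\mapsto\lambda_g^{-1}g_*\mu$ defines an action of $G$ on $\mathcal M_0$ by continuous affine maps. By amenability it has a fixed point, and this is a quasi-invariant Radon measure. $\hfill\square$

\section{Proof of Theorem B}

Being metabelian can be checked on finitely generated subgroups, so we assume that $G$ is finitely generated and non-abelian. It has finitely many global fixed points, and it acts faithfully on the interval between two consecutive ones. We may thus assume that there is no global fixed point in $(0,1)$.

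Suppose that $G$ preserves a Radon measure on $(0,1)$. The elements of $[G,G]$ have translation number zero, so they fix the support of the measure pointwise (see \cite{plante,navas-book}). This support is infinite, so $[G,G]$ is trivial, contrary to our assumption. By Lemma \ref{lem:prox}, $G$ is therefore proximal.

Let $S$ be a finite symmetric generating set. Distinct elements of $G$ agree at only finitely many points, so some $r\in S$ satisfies $r\le s$ near $0$ for all $s\in S$. By symmetry of $S$ we also have $s\le r^{-1}$ near $0$. Thus $r$ satisfies the hypotheses of Lemma \ref{lem:kopell} on $W=(0,b)$, where $b$ is its least positive fixed point.

The set $\Lambda$ accumulates at $0$, so it has a hyperbolic point $q$ in $W$. Take a non-trivial $g\in[G,G]$. Then $r^{-n}gr^n\to\id$ in $C^2$ near $q$. For large $n$ this map moves $q$, because $g$ fixes only finitely many of the points $r^n(q)$. So $G$ is not discrete at $q$. By Corollary \ref{cor:affine} it is conjugate to a group of affine maps, and hence it is metabelian.

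This proves the first assertion. The assertion on $\Diff^\omega_+([0,1])$ follows, since metabelian groups are amenable.

Finally, let $G\subseteq\Diff^\omega_+(S^1)$ be amenable. It preserves a probability measure. The rotation number is then a homomorphism, and its kernel fixes the support of the measure pointwise. If the support is infinite, this kernel is trivial by analyticity, and $G$ is abelian. If the support is finite, a subgroup of finite index fixes a point. Cutting the circle at that point embeds this subgroup in $\Diff^\omega_+([0,1])$, so it is metabelian. Conversely, virtually metabelian groups are amenable. $\hfill\square$

\end{document}
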